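\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=28mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newenvironment{pf}{{\noindent\bf Proof. }}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\sN}{\mathsf N}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\vskip2mm\noindent Step #1.}

\begin{document}

\begin{center}\large\bf
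The exponent 3 is sharp for conservation of the Hamiltonian\\
in the inviscid SQG equation
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip5mm

\begin{center}
\begin{minipage}{135mm}
\footnotesize
{\sc Abstract. }
Weak solutions of the unforced inviscid surface quasi-geostrophic (SQG)
equation conserve the Hamiltonian if they belong to $L^3$. We prove that the
exponent $3$ cannot be lowered. In a bounded domain with the Dirichlet
condition, in the plane and on the torus, there is a nonzero weak solution
with zero initial datum which is continuous in time with values in $L^p$ for
every $p<3$, and in $H^s$ for some $s>0$. On the torus the same holds with
critical dissipation. The largest exponent known before was $p=4/3+10^{-5}$.
The proof is a convex integration with ring-shaped waves whose profile solves
the Peierls--Nabarro equation, followed at each stage by a concentration of
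the error on thin moving slabs.
\end{minipage}
\end{center}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $\Omega$ be (a) a smooth bounded domain in $\R^2$, (b) the plane $\R^2$,
or (c) the torus $\T^2=(\R/2\pi\Z)^2$. This paper is about weak solutions of
\begin{equation}\label{SQG}
\partial_t\theta+u\cdot\nabla\theta+d\Lambda\theta=0,\qquad
u=\nabla^\perp\Lambda^{-1}\theta,\qquad 0<t<T,\ x\in\Omega .
\end{equation}
Here $\nabla^\perp=(-\partial_2,\partial_1)$ and $\Lambda=(-\Delta)^{1/2}$.
The Laplacian carries the Dirichlet condition in case (a), and
$\Lambda^{-1}$ annihilates constants in case (c). Our subject is the inviscid
equation, $d=0$. In case (c) only, we also allow critical dissipation,
$0<d\le1$. A weak solution is a function $\theta\in C([0,T];L^2)$ which
satisfies \eqref{SQG} in the sense of distributions, with
$u\cdot\nabla\theta=\operatorname{div}(u\theta)$. Our aim is to determine the
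integrability that forces conservation of the Hamiltonian
\[
\mathcal H(\theta)=\frac12\int_\Omega\theta\,\Lambda^{-1}\theta\,dx .
\]

We begin with what is known about existence. In bounded domains, local strong
solutions were constructed by Constantin and Nguyen \cite{CN2}. Iwabuchi
\cite{Iw} recently reached the critical Besov space $\dot B^2_{2,1}$ of the
Dirichlet Laplacian, with uniqueness among Lipschitz solutions. Global weak
solutions bounded in $L^2$ go back to Resnick \cite{Re}; see Marchand
\cite{Ma} for $L^p$ data and \cite{CN1} for bounded domains. Suitable
approximation procedures give weak solutions that conserve $\mathcal H$, even
for data in $L^{4/3}$ or $L^{4/3,2}$ (De Rosa, Latocca and Park \cite{DLP},
De Rosa and Yuzbasioglu \cite{DY}, Constantin, Ignatova and Nguyen
\cite{CIN}).

For an arbitrary weak solution on $\T^2$, Isett and Vicol \cite{IV} proved
that $\mathcal H$ is conserved if $\theta\in L^3((0,T)\times\T^2)$. The first
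solutions that do not conserve $\mathcal H$ are due to Buckmaster, Shkoller
and Vicol \cite{BSV}; see also Isett and Ma \cite{IM}, and Cheng, Kwon and Li
\cite{CKL} for stationary solutions. In the H\"older scale the problem was
settled by Dai, Giri and Radu \cite{DGR} and by Isett and Looi \cite{IL}, who
obtained non-conservative solutions with $\Lambda^{-1}\theta\in C_tC^\gamma$
for any $\gamma<1$. These theorems place $\theta$ only in spaces of negative
order. In the Lebesgue scale, the best result known to us is that of Bru\`e,
Jin and Nguyen \cite{BJN}, who reached $C_tL^p(\T^2)$ with $p=4/3+10^{-5}$.
This leaves open almost the whole interval $4/3<p<3$. The interval contains
the class $p=2$ of Resnick, in which the kinetic energy is finite and the
product $u\theta$ is integrable.

We close this gap. In cases (a) and (b), let $Q$ be any open square with sides
parallel to the axes and $\overline Q\subset\Omega$. In case (c), let
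$Q=\T^2$. Put $\kappa=10^{-3}$.

\begin{thm}\label{thm:1}
For every $T>0$ there is a weak solution $\theta\not\equiv0$ of \eqref{SQG}
which has mean zero, is supported in $\overline Q$, vanishes for $t$ near $0$,
and satisfies
\begin{equation}\label{reg}
\theta\in C([0,T];W^{s,p}(\Omega))\quad\text{for all }1<p<3
\text{ and }0\le s<\kappa\Big(\frac3p-1\Big).
\end{equation}
In particular $\mathcal H(\theta(t))$ is not constant. In cases {\rm(b)} and
{\rm(c)} the solution can be chosen to vanish also for $t$ near $T$.
\end{thm}

Such solutions are abundant. Let $\mathscr K$ be the span of
$1,x_1,x_2,|x|^2$ in cases (a) and (b), and the space of constants in case
(c). We write $\cE(\theta)$ for the left-hand side of the first equation in
\eqref{SQG}.

\begin{thm}\label{thm:2}
Let $\bar\theta\in C_c^\infty(\R\times Q)$ and $0<t_1<t_2$. Suppose that, for
all $t$ in a neighborhood of $[0,T]$, the function $\cE(\bar\theta)(t)$ is
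orthogonal to $\mathscr K$, and is zero if $t\notin[t_1,t_2]$. Then for every
$\eta>0$ there is a weak solution $\theta$ of \eqref{SQG}, supported in
$\overline Q$ and satisfying \eqref{reg}, such that
\[
\sup_{0\le t\le T}\Big|\int(\theta-\bar\theta)(t)\,\varphi\,dx\Big|
\le\eta\|\varphi\|_{C^2}\quad\text{for all }\varphi\in C^2(\overline Q),
\]
and $\theta(t)=\bar\theta(t)$ for $t\le t_1-\eta$. In cases {\rm(b)} and
{\rm(c)} we also have $\theta(t)=\bar\theta(t)$ for $t\ge t_2+\eta$.
\end{thm}

\noindent{\bf Remark. }(1) The range $p<3$ is optimal in all three cases.
Suppose that a weak solution supported in $\overline Q$ belongs to
$L^3_{t,x}$. Then $u\theta\in L^{3/2}_{t,x}$ and
$\nabla\Lambda^{-1}\theta\in L^3_{t,x}$ near $\overline Q$. After a
mollification in time we may test the equation with $\Lambda^{-1}\theta$, and
the nonlinear term disappears because $u\cdot\nabla\Lambda^{-1}\theta=0$. So
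$\mathcal H$ is constant if $d=0$ and nonincreasing if $d>0$, and
$\theta(0)=0$ implies $\theta\equiv0$.

\vskip2mm\noindent
(2) Taking $p=2$ gives solutions in $C([0,T];H^s)$, $s<\kappa/2$, that
conserve neither $\mathcal H$ nor the $L^2$ norm. For $d=0$, the symmetry
$\theta(t)\mapsto-\theta(T-t)$ gives nonzero solutions that come to rest in
finite time. On $\T^2$ with $d=0$, any two smooth functions of mean zero are
joined by a solution in the class \eqref{reg}: apply Theorem~\ref{thm:2} to
two local smooth solutions cut off in time.

\vskip2mm\noindent
(3) For $d>0$ the equation is globally well posed for smooth data
\cite{CV,KNV}. Theorem~\ref{thm:1} and Remark (1) show that the zero solution
of the critical equation is unique in $C_tL^p(\T^2)$, $p\ge2$, exactly when
$p\ge3$.

\vskip2mm\noindent
(4) We have not optimized $\kappa$, and we do not claim that the range of $s$
is sharp. Nor do we claim that $\|\theta(t)\|_{L^2}$ can be made monotone.

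\vskip3mm

We outline the proof. As in \cite{BSV,IM}, we construct smooth solutions of
$\cE(\theta_q)=\nabla^\perp\cdot\operatorname{div}R_q$ with $R_q\to0$. Up to
factors $K^{o(1)}$, one stage multiplies the frequency by a large number $K$,
the amplitude by $a=K^\kappa$, and the area occupied by the error at each time
by $a^{-3}$. The $p$-th power of the $L^p$ norm of the increment is therefore
multiplied by $a^{p-3}$. To reach every $p<3$ we cannot lose any fixed power
of $a$, and this causes two difficulties.

First, the new waves are stronger than the flow that carries them. A wave
$a\cos(K\Phi)$ with a transported phase interacts with itself at order $a^2$
as soon as $|\nabla\Phi|$ varies along the level curves of $\Phi$, whereas
only a force of order $a$ is admissible. We use waves whose level curves are
closed and whose profile depends on $|\nabla\Phi|$ through the explicit
periodic solutions of the Peierls--Nabarro equation (see Toland \cite{To}).
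The term of order $a^2$ then vanishes identically
(Lemma~\ref{lem:profile}). Different rings are kept disjoint by means of a
corrector that oscillates rapidly in time. This device is a version of the
Newton step of Giri and Radu \cite{GR}, which was used for SQG in
\cite{DGR,IL}.

Second, the new error has to be concentrated without raising its frequency. We
do this after the waves have been added, by multiplying the error by a sharply
peaked function of $\omega t-\sigma x_1$. On functions that share the phase of
the waves, the linearized equation acts at a rate $a^{O(1)}$ instead of $aK$.
We can therefore take $\omega=K^{3/4}$ and remove the resulting discrepancy to
any order (Proposition~\ref{prop:main}). Concentration by temporal correctors
goes back to Cheskidov and Luo \cite{CL}, and the use of intermittency to
\cite{BV,BMNV,NV}. The treatment of compact supports through moment conditions
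follows an idea of Isett and Oh \cite{IO}.

\medskip

Section 2 contains the facts we need about the kernel of $\Lambda^{-1}$, a
calculus for oscillating functions, and the construction of the rings.
Section 3 contains the two halves of one stage, and then the proofs of the
theorems.

\medskip

\noindent{\bf Notations.} We write $z=(t,x)$ and
$\{f,g\}=\nabla^\perp f\cdot\nabla g$. The gradient $\nabla$ is spatial, while
$\partial^\alpha$ denotes derivatives in all variables. We put
\[
u[f]=\nabla^\perp\Lambda^{-1}f,\qquad \cN(f,g)=u[f]\cdot\nabla g,\qquad
\cB(f,g)=\cN(f,g)+\cN(g,f).
\]
For a symmetric matrix field $R$ let
$\cD R=\sum_{i,j}\partial_i^\perp\partial_jR_{ij}$. This operator annihilates
scalar multiples of the identity matrix. A \emph{stress} is a traceless
symmetric matrix field, and for a stress
\[
\cD R=(\partial_1^2-\partial_2^2)R_{12}-2\partial_1\partial_2R_{11}.
\]
Finally, $\mathsf m(\xi)$ is the traceless part of $|\xi|^{-3}\xi\otimes\xi$.

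%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

Subsection 2.1 isolates the role of the domain. Subsection 2.2 replaces the
nonlocal operators by differential operators when they act on oscillating
functions. Subsections 2.3 and 2.4 introduce the profile of the waves and
their arrangement in space-time.

\subsection{The kernel and a right inverse of $\cD$}

\begin{lem}\label{lem:kernel}
The kernel $G$ of $\Lambda^{-1}$ is smooth off the diagonal, and
$G^{\rm reg}(x,y)=G(x,y)-(2\pi|x-y|)^{-1}$ is smooth near the diagonal. For
$\theta\in C_c^\infty(Q)$ and $\mathsf p\in\mathscr K$ we have in case
{\rm(a)}
\begin{equation}\label{moment}
\int\cN(\theta,\theta)\,\mathsf p\,dx
=-\iint\nabla_x^\perp G^{\rm reg}(x,y)\cdot\nabla\mathsf p(x)\,
\theta(x)\theta(y)\,dx\,dy .
\end{equation}
In cases {\rm(b)} and {\rm(c)} the left-hand side is zero.
\end{lem}

\begin{pf}
The first assertion is classical in cases (b) and (c). In case (a) we use
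$\Lambda^{-1}=\pi^{-1/2}\int_0^\infty t^{-1/2}e^{t\Delta}dt$. By the maximum
principle, the difference between the free and the Dirichlet heat kernels lies
between $0$ and $(4\pi t)^{-1}$, and tends to zero locally uniformly in
$\Omega\times\Omega$ as $t\to0$. Extended by zero to $t\le0$, it is
annihilated by $2\partial_t-\Delta_x-\Delta_y$. By interior estimates, all its
derivatives in $(x,y)$ are $O((1+t)^{-1})$ for $t>0$, locally uniformly. Hence
$G^{\rm reg}\in C^\infty(\Omega\times\Omega)$.

For the second assertion we integrate by parts and symmetrize in $x$ and $y$.
The singular part of $G$ contributes nothing, since
$(x-y)^\perp\cdot(\nabla\mathsf p(x)-\nabla\mathsf p(y))=0$.
\end{pf}

In case (a) we replace $G^{\rm reg}$ by a function in $C_c^\infty(\R^4)$ that
agrees with it near $\overline Q\times\overline Q$, and we work on $\R^2$.
This does not change \eqref{SQG} for functions supported in $\overline Q$.

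\begin{lem}\label{lem:inverse}
In cases {\rm(a)} and {\rm(b)} fix a closed square $Q_0\subset Q$, and let $Q'$
be any closed square with $Q_0\subset Q'\subset Q$, both with sides parallel
to the axes. In case {\rm(c)} let $Q'=\T^2$. There is a linear operator
$\mathcal R$ which maps smooth functions $f\perp\mathscr K$ supported in $Q'$
to smooth stresses supported in $Q'$, preserves smooth dependence on $t$, and
satisfies
\[
\cD\mathcal Rf=f,\qquad\|\mathcal Rf\|_{L^\infty}\le C\|f\|_{L^\infty},
\]
with $C$ independent of $Q'$.
\end{lem}

\begin{pf}
On $\T^2$ we take the Fourier multiplier
\begin{equation}\label{Y}
\mathsf Y(\xi)=-|\xi|^{-4}(\xi^\perp\otimes\xi+\xi\otimes\xi^\perp),
\end{equation}
which maps $L^2$ to $H^2\subset L^\infty$. In the plane, fix
$\chi=\chi_1(x_1)\chi_2(x_2)\in C_c^\infty(Q_0)$ with $\int\chi_i=1$. With
$F=\int f\,dx_1$ we have
\[
f=\chi\int f+\partial_1\int_{-\infty}^{x_1}(f-\chi_1F)
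+\partial_2\Big(\chi_1\int_{-\infty}^{x_2}\Big(F-\chi_2\int f\Big)\Big),
\]
and both differentiated functions are supported in $Q'$. Applying this three
times gives
$f=\sum_{|\alpha|\le2}c_\alpha\partial^\alpha\chi
+\sum_{|\alpha|=3}\partial^\alpha f_\alpha$,
where the $c_\alpha$ are constants and
$|c_\alpha|+|f_\alpha|\le C\|f\|_{L^\infty}$. Orthogonality to $\mathscr K$
gives $c_\alpha=0$ for $|\alpha|\le1$, and $c_{(2,0)}+c_{(0,2)}=0$. It remains
to note that every cubic monomial lies in the ideal generated by
$\xi_1^2-\xi_2^2$ and $\xi_1\xi_2$.
\end{pf}

\subsection{Oscillating functions}

The following conventions hold until the end of the proof of
Proposition~\ref{prop:main}. We fix $0<\varepsilon\le10^{-4}$, take $K$ large,
and put
\[
a=K^\kappa,\qquad\nu=K^\varepsilon,\qquad\text{so that }\nu^{10}\le a .
\]
Space is dilated by a factor $\lambda\in[K,K^{2/\varepsilon}]$. Thus
$\Lambda^{-1}$ has the kernel $\lambda^{-1}G(x/\lambda,y/\lambda)$ on $\R^2$
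or on $\lambda\T^2$. In the plane, all stresses and amplitudes are supported
in $|x|\le C\lambda$. Functions on the torus are regarded as periodic
functions on $\R^2$.

For a positive number or function $\delta$ we write
\[
F=O_L(\delta)\quad\text{if}\quad
|\partial^\alpha F|\le C_\alpha\,\delta\,L^{|\alpha|}
\text{ pointwise, for every }\alpha .
\]
Asymptotic series and iterations are stopped after $M$ terms, where $M$ is a
large integer. Constants may depend on $\varepsilon$, $M$, $\Omega$, $Q$ and
the constants in the hypotheses. They never depend on $K$, $\lambda$ or the
index of a Fourier mode. We call $F$ \emph{negligible} if, for every $N$, we
have $\|F\|_{C^N_{t,x}}\le CK^{-N}$ whenever $M$ is large enough in terms of
$N$ and $\varepsilon$. We write $F\approx F'$ if $F-F'$ is negligible. The
powers of $K$ in our size estimates do not depend on $M$. Hence negligible
terms remain negligible when they are differentiated or multiplied by any of
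the functions below.

The next lemma is a form of the microlocal lemmas of \cite{IV,IM}, carried to
all orders.

\begin{lem}\label{lem:wkb}
Let $L\ge1$ and $c\nu L\le\mu\le K^2$. Let $\Phi$ be real and smooth on the
$c/L$-neighborhood of a closed space-time set $\Sigma$, with
\begin{equation}\label{phase}
|\nabla\Phi|\ge c,\qquad\nabla\Phi=O_L(1),\qquad\partial_t\Phi=O_L(K).
\end{equation}
Put $\Psi=\mu\Phi$; on the torus, assume that $e^{i\Psi}$ is periodic. There
are operators
\[
\mathsf G_\Psi b=\sum_{l=0}^M\frac{G_lb}{\mu^{1+l}},\qquad
\mathsf Z_\Psi b=\sum_{l=0}^M\frac{Z_lb}{\mu^{2+l}},\qquad
\mathsf S_\Psi(b,b')=\sum_{l=0}^M\frac{S_l(b,b')}{\mu^{1+l}},
\]
the last two with values in stresses, such that for $b,b'=O_L(K)$ supported in
$\Sigma$,
\begin{align}
\Lambda^{-1}(be^{i\Psi})&\approx e^{i\Psi}\,\mathsf G_\Psi b,\label{w1}\\
be^{i\Psi}&\approx\cD(e^{i\Psi}\,\mathsf Z_\Psi b),\label{w2}\\
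\cB(be^{i\Psi},b'e^{-i\Psi})&\approx\cD\,\mathsf S_\Psi(b,b').\label{w3}
\end{align}
Here $G_l$ and $Z_l$ are universal linear, and $S_l$ bilinear, differential
expressions. Each of their terms is a smooth function of $\nabla\Phi$ times a
product of spatial derivatives of $\nabla\Phi$ and of the amplitudes, with $l$
derivatives in total. Moreover
\[
G_0b=b/|\nabla\Phi|,\qquad S_0(b,b')=bb'\,\mathsf m(\nabla\Phi).
\]
\end{lem}

\noindent{\bf Remark. }
These operators do not enlarge supports. If $b=O_L(\delta)$ and
$b'=O_L(\delta')$, the Leibniz rule gives
\begin{equation}\label{sizes}
\mathsf G_\Psi b=O_L(\delta/\mu),\qquad
\mathsf Z_\Psi b=O_L(\delta/\mu^2),\qquad
\mathsf S_\Psi(b,b')=O_L(\delta\delta'/\mu).
\end{equation}
Omitting the term $l=0$ gains a factor $L/\mu$. Formula \eqref{w1} also
describes $u[\,\cdot\,]$ and, on the torus, $\Lambda=-\Delta\Lambda^{-1}$.
Complex conjugation corresponds to $\Psi\mapsto-\Psi$, so the sums of modes
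constructed below are real.

\vskip2mm

\begin{pf}
Step 1. Let $F$ be smooth on $\R^2\setminus\{0\}$ and homogeneous of degree
$-1$. Let $h$ be smooth and supported in a disc about $0$ on which
$|\nabla\varphi|\ge c$, where $\varphi(y)=\xi\cdot y+r(y)$ and
$r(y)=O(|y|^2)$. We claim that, as $\mu\to\infty$,
\begin{equation}\label{asym}
\int Fh\,e^{-i\mu\varphi}dy\sim\sum_\alpha\frac1{\alpha!}\,
\widehat{y^\alpha F}(\mu\xi)\,\partial^\alpha(he^{-i\mu r})(0),
\end{equation}
uniformly for $h,\varphi$ in bounded subsets of $C^\infty$.

Insert a cutoff $\chi(\mu^{2/3}y)$ with $\chi=1$ near $0$. The complementary
part is $O(\mu^{-\infty})$, because each integration by parts gains
$\mu^{-1/3}$. On the support of the cutoff, the derivatives of $he^{-i\mu r}$
of order $m$ are $O(\mu^{m/2})$. So the Taylor remainder of order $m$ is
$O(\mu^{-m/6})$. For each Taylor monomial, removing the cutoff costs
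$O(\mu^{-\infty})$. Indeed, the Fourier transform of $(1-\chi)y^\alpha F$
decays rapidly at infinity, and after scaling it is evaluated at
$\mu^{1/3}\xi$. This proves \eqref{asym}.

A term in \eqref{asym} that contains $j$ factors
$\mu\partial^{\alpha_i}r(0)$, necessarily with $|\alpha_i|\ge2$, is
homogeneous in $\mu$ of degree $-1-l$, where $l=|\alpha|-j\ge|\alpha|/2$. This
$l$ is the total number of derivatives that fall on $h$ and on
$\nabla\varphi$. The only term with $l=0$ is $\widehat F(\mu\xi)h(0)$.

\step2
Let $G^\circ(|y|)$ be $(2\pi|y|)^{-1}$ multiplied by a smooth radial cutoff at
distance $c'/L$, with $c'$ small. By Lemma~\ref{lem:kernel}, the rest of the
kernel of $\Lambda^{-1}$ is $O_L(L)$. It acts negligibly on $be^{i\Psi}$,
because each integration by parts gains $L/\mu\le C/\nu$ and the domain of
integration has area at most $CK^{4/\varepsilon}$. So we may use the kernel
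$G^\circ$. After a dilation by $L$ we can apply Step 1, with $\mu/L$ as the
large parameter.

For \eqref{w1} we take $F=(2\pi|y|)^{-1}$, so that $\widehat F=|\xi|^{-1}$,
and $\varphi(y)=\Phi(x)-\Phi(x-y)$.

For \eqref{w3} we use an identity of Irving--Kirkwood type \cite{IK}. With the
kernel $G^\circ$,
\begin{equation}\label{IK}
\cB(f,g)=\cD\int_0^1\!\!\int\frac{(G^\circ)'(|y|)}{|y|}\,y\otimes y\;
f(x+(1-\tau)y)\,g(x-\tau y)\,dy\,d\tau .
\end{equation}
To see this, pair the left-hand side with a test function $\psi$. With
$y=x-x'$ the result is
\[
\iint\frac{(G^\circ)'(|y|)}{|y|}\,
y\cdot\big(\nabla^\perp\psi(x)-\nabla^\perp\psi(x')\big)f(x)g(x')\,dx\,dx',
\]
and \eqref{IK} follows from the fundamental theorem of calculus. Now apply
Step 1 with $F=-y\otimes y/(2\pi|y|^3)$ and
$\varphi(y)=\Phi(x-\tau y)-\Phi(x+(1-\tau)y)$. From
$y\otimes y/|y|^3=|y|^{-1}{\rm Id}-\nabla^2|y|$ we get
$\widehat F(\xi)=-\xi^\perp\otimes\xi^\perp/|\xi|^3$, whose traceless part is
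$\mathsf m(\xi)$.

For \eqref{w2}, the matrix \eqref{Y} satisfies
\[
\cD\big(\mu^{-2}b\,\mathsf Y(\nabla\Phi)e^{i\Psi}\big)
=(b+\mu^{-1}P_1b+\mu^{-2}P_2b)\,e^{i\Psi},
\]
where $P_l$ is an expression with $l$ derivatives. We invert the operator in
parentheses by a truncated Neumann series.

In all three cases the remainder is at most $CK^{C(\varepsilon)}\nu^{-M}$ in
the supremum norm. Its $C^{2N}$ norm is bounded by a power of $K$ that does
not depend on $M$. By interpolation it is negligible.
\end{pf}

We shall use Lemma~\ref{lem:wkb} together with the identity
\begin{equation}\label{bracket}
\{be^{i\Psi},b'e^{i\Psi'}\}=e^{i(\Psi+\Psi')}
\big(\{b,b'\}+ib\{\Psi,b'\}+ib'\{b,\Psi'\}-bb'\{\Psi,\Psi'\}\big).
\end{equation}

\subsection{A profile without leading self-interaction}

For $0<k<1$ let $r=\sqrt{(1-k)/(1+k)}$, and define
\[
c_n(k)=2k(-1)^{(|n|-1)/2}r^{|n|}\quad(n\text{ odd}),\qquad
c_n(k)=0\quad(n\text{ even}).
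\]
These coefficients and their derivatives decay exponentially in $n$, locally
uniformly in $k$. We put $\mathsf e(k)=\sum_{n>0}c_n(k)^2/n>0$.

\begin{lem}\label{lem:profile}
Let $\Phi$ and $\beta$ be smooth, with $0<k:=|\nabla\Phi|<1$ and
$\{\beta,\Phi\}=0$. For $n\neq0$ put $w_n=\beta c_n(k)$ and
$p_n=w_n/(|n|k)$. Then for every $l\in\Z$,
\begin{equation}\label{cancel}
\sum_{n+n'=l}\big(np_n\{\Phi,w_{n'}\}+n'w_{n'}\{p_n,\Phi\}\big)=0 .
\end{equation}
\end{lem}

\begin{pf}
Let $P(k,\tau)=4\operatorname{Re}\arctan(re^{i\tau})=2\arctan y$, where
$y=2r\cos\tau/(1-r^2)$. The Taylor series of $\arctan$ gives
$P=\sum_{n\ne0}c_n(k)e^{in\tau}/(|n|k)$. Since $k=(1-r^2)/(1+r^2)$,
\[
\sum_nc_n(k)e^{in\tau}
=4k\operatorname{Re}\frac{re^{i\tau}}{1+r^2e^{2i\tau}}
=\frac{2y}{1+y^2}=\sin P .
\]
This is the Peierls--Nabarro equation $k|\partial_\tau|P=\sin P$. Multiply the
left-hand side of \eqref{cancel} by $ie^{il\tau}$ and sum over $l$. With the
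brackets taken at fixed $\tau$, the result is
\[
\beta P_\tau\{\Phi,\beta\sin P\}+\beta(\sin P)_\tau\{\beta P,\Phi\}
=\beta^2\{\Phi,k\}\big(P_\tau(\sin P)_k-(\sin P)_\tau P_k\big),
\]
which is zero.
\end{pf}

\subsection{Rings on a space-time lattice}

We write $\zeta=(\zeta_0,y)\in\R\times\R^2$. Take four disjoint congruent
elongated ellipses in the $y$-plane, the $j$-th one rotated by $(j-1)\pi/4$.
Let $\Phi^\circ\in C_c^\infty(\R^2)$ equal one half of the signed distance to
each ellipse in a tubular neighborhood of it, the four neighborhoods being
disjoint. Fix $0\not\equiv\chi\in C_c^\infty(-1,1)$ and a small
$\delta_*>0$. Let
\[
\beta_j^\circ(\zeta)=\chi(\zeta_0)\,\chi(\Phi^\circ(y)/\delta_*)
\]
in the $j$-th neighborhood, and $\beta_j^\circ=0$ elsewhere. Put
\[
\mathsf M_j=\int(\beta_j^\circ)^2\,\mathsf e(1/2)\,
\mathsf m(\nabla\Phi^\circ)\,d\zeta .
\]
As $\delta_*\to0$, the matrix $\mathsf M_1/\delta_*$ tends to a positive
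multiple of the traceless part of $\oint\mathbf n\otimes\mathbf n$, where
$\mathbf n$ is the unit normal of the first ellipse. This is not zero when the
ellipse is elongated. We fix $\delta_*$ so that $\mathsf M_1\ne0$. A rotation
by $\pi/4$ acts on traceless symmetric matrices as a rotation by $\pi/2$.
Hence
\begin{equation}\label{basis}
\mathsf M_1,\mathsf M_2\text{ form a basis},\qquad
\mathsf M_3=-\mathsf M_1,\qquad\mathsf M_4=-\mathsf M_2 .
\end{equation}
Let $\mathcal C\subset\R^3$ be a ball about $0$ that contains the
$1$-neighborhoods of the supports of the $\beta_j^\circ$.

Let $r_0,r_1,r_2$ be the roots of the irreducible polynomial $X^3-3X+1$, all
of which are real. Let $\Gamma^*$ be the lattice of the vectors
$c_*(f(r_0),f(r_1),f(r_2))$ with $f\in\Z[X]$ and $\deg f\le2$. Let
$\Gamma=\{\zeta:\zeta\cdot\Gamma^*\subset2\pi\Z\}$, and let $|\Gamma|$ be its
covolume. We take $c_*$ so small that the translates of $2\mathcal C$ by
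$\Gamma$ are disjoint. For $f\neq0$ the product $f(r_0)f(r_1)f(r_2)$ is a
nonzero integer. So every coordinate of every $\xi\in\Gamma^*\setminus\{0\}$
has modulus at least $c|\xi|^{-2}$. Put
\[
\sN z=(\nu^7t,\nu^3x),\qquad\Psi_\xi(z)=\xi\cdot\sN z .
\]
Then
\begin{equation}\label{dioph}
|\partial_t\Psi_\xi|\ge c\nu^5,\qquad c\nu\le|\nabla\Psi_\xi|\le2\nu^4
\qquad\text{for }\xi\in\Gamma^*,\ 0<|\xi|\le2\nu .
\end{equation}
On the torus we round the spatial coordinates of three generators of
$\Gamma^*$ to multiples of $(\nu^3\lambda)^{-1}$. This makes all
$e^{i\Psi_\xi}$ and the set $\sN^{-1}\Gamma$ periodic. It moves the vectors
with $|\xi|\le2\nu$ by $O(\nu^{-2}/\lambda)$. So \eqref{dioph} persists, and
the translates of $\mathcal C$ remain disjoint.

Let $\cP(\delta)$ be the class of sums
\[
F=\sum_{\xi\in\Gamma^*}F_\xi\,e^{i\Psi_\xi},\qquad
F_\xi=O_1\big(\delta(1+|\xi|)^{-m}\big)\text{ for every }m .
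\]
The coefficients are part of the data, and statements about the support of $F$
refer to all of them. Let $\cP^*(\delta)$ be the subclass in which only the
modes $0<|\xi|\le\nu$ occur. Every element of $\cP(\delta)$ is
$O_{\nu^7}(\delta)$.

\begin{lem}\label{lem:lattice}
Let $\delta,\delta'\le1$.
\begin{enumerate}
\item For $1\le j\le4$, let $\gamma_j(z)=O_1(\delta)$, and let
$T_j(z_0;\zeta)=O_1(\delta')$ vanish for $\zeta\notin\mathcal C$. Then
\begin{equation}\label{Tdef}
(\cT\gamma)(z):=\sum_j\sum_{z_0\in\sN^{-1}\Gamma}
\gamma_j(z_0)\,T_j(z_0;\sN(z-z_0))
\end{equation}
belongs to $\cP(\delta\delta')$, with the coefficients
\begin{equation}\label{poisson}
(\cT\gamma)_\xi(z)=\frac1{|\Gamma|}\sum_j\int\gamma_j(z-\sN^{-1}\zeta)\,
T_j(z-\sN^{-1}\zeta;\zeta)\,e^{-i\xi\cdot\zeta}d\zeta .
\end{equation}
\item Let $\phi\in\cP^*(\delta)$ and $\phi'\in\cP^*(\delta')$. Then
$u[\phi]\approx u^\sharp[\phi]\in\cP^*(\delta)$, where $u^\sharp$ is linear.
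Moreover $\cB(\phi,\phi')\approx\cD S$ with $S\in\cP(\nu^2\delta\delta')$.
Supports are not enlarged.
\end{enumerate}
\end{lem}

\begin{pf}
(1) For fixed $z$, apply the Poisson summation formula to the function
$\zeta\mapsto\gamma_j(z-\sN^{-1}\zeta)T_j(z-\sN^{-1}\zeta;\zeta)$ on the set
$\sN z-\Gamma$. This gives \eqref{poisson}. Integration by parts in $\zeta$
gives the decay in $\xi$.

(2) By \eqref{dioph}, Lemma~\ref{lem:wkb} applies with $L=1$ to $\Psi_\xi$ for
$0<|\xi|\le2\nu$. We put
$u^\sharp[\phi]=\nabla^\perp\sum_\xi e^{i\Psi_\xi}\mathsf G_{\Psi_\xi}\phi_\xi$.
In $\cB(\phi,\phi')$, pairs of modes with $\xi+\xi'=0$ are treated by
\eqref{w3}. For the other pairs, the gradient costs $\nu^4$, and \eqref{w2}
with the phase $\Psi_{\xi+\xi'}$ gains $\nu^{-2}$. The rapid decay of the
coefficients is preserved under convolution.
\end{pf}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Theorems \ref{thm:1} and \ref{thm:2}}

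We first describe one stage in the dilated variables. Let $\Theta=O_1(1)$ be a
real function, let $U=O_1(1)$ be a real vector field, and let
$0\le\tilde d\le1/K$, with $\tilde d=0$ in the plane. The linearized operator
is
\[
\cL v=\partial_tv+U\cdot\nabla v+u[v]\cdot\nabla\Theta+\tilde d\Lambda v .
\]
Lemma~\ref{lem:linear} chooses the strengths of the rings.
Proposition~\ref{prop:waves} adds the waves, and
Proposition~\ref{prop:main} concentrates the resulting error.

The rings are deformed as follows. For a vector field
$\cU(z_0;\zeta)=O_1(1)$, let $Y(z_0;\zeta)$ solve
\[
\partial_{\zeta_0}Y+\nu^{-4}\,\cU\cdot\nabla_yY=0,\qquad Y|_{\zeta_0=0}=y .
\]
For $\zeta\in\mathcal C$ put
\[
\Phi^\cU=\Phi^\circ(Y),\qquad\beta_j^\cU=\beta_j^\circ(\zeta_0,Y),\qquad
T_j^\cU=(\beta_j^\cU)^2\,\mathsf e(|\nabla_y\Phi^\cU|)\,
\mathsf m(\nabla_y\Phi^\cU).
\]
By the smooth dependence of flows on parameters, $Y=y+O_1(\nu^{-4})$ on
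$\mathcal C$. So the $\beta_j^\cU$ have disjoint supports inside $\mathcal C$,
and $|\nabla_y\Phi^\cU|=1/2+O(\nu^{-4})$ on a fixed neighborhood of these
supports. Also $\{\beta_j^\cU,\Phi^\cU\}=0$. For the same reason,
\begin{equation}\label{lip}
\cU-\cU'=O_1(\delta)\quad\Longrightarrow\quad T_j^\cU-T_j^{\cU'}=O_1(\delta).
\end{equation}
Let $\cU^0(z_0;\zeta)=U(z_0+\sN^{-1}\zeta)$, and let $\cT^0$ be the operator
\eqref{Tdef} with $T_j=T_j^{\cU^0}$.

\begin{lem}\label{lem:linear}
Let $E\in\cP(\delta)$ be a real stress, with $\delta\le1$. There exist
nonnegative functions $\gamma_j=O_1(\delta)$, a function
$\phi\in\cP^*(\nu^3\delta)$ and a stress $E'=O_1(K^{-2})$, all supported
within distance $1/4$ of $\supp E$, such that
\[
\cL\phi+\cD(E+\cT^0\gamma)\approx\cD E' .
\]
\end{lem}

\begin{pf}
Step 1. (The mode $\xi=0$.) For $\gamma=O_1(\delta')$, formula
\eqref{poisson} and the estimate for $Y$ give
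\[
(\cT^0\gamma)_0=|\Gamma|^{-1}\sum_j\gamma_j\mathsf M_j+O_1(\nu^{-3}\delta').
\]
Given a stress $F=O_1(\delta')$, write
$-|\Gamma|F=f_1\mathsf M_1+f_2\mathsf M_2$. Take a cutoff $\chi=O_1(1)$ which
is nonnegative, equals $1$ on $\supp F$, and is supported within distance
$\varepsilon/100$ of that set. Put
\[
\gamma_1=C\delta'\chi+f_1,\qquad\gamma_2=C\delta'\chi+f_2,\qquad
\gamma_3=\gamma_4=C\delta'\chi .
\]
These functions are nonnegative for large $C$. By \eqref{basis},
$F+(\cT^0\gamma)_0=O_1(\nu^{-3}\delta')$. We start from $F=E_0$, repeat this
$\lceil1/\varepsilon\rceil$ times, and add the functions obtained. The result
is $\gamma\ge0$ with $\gamma=O_1(\delta)$ and
$E':=E_0+(\cT^0\gamma)_0=O_1(K^{-2})$.

\step2 (The other modes.) Let $F=E+\cT^0\gamma\in\cP(\delta)$. The sum of its
modes with $|\xi|>\nu$ is negligible. For $0<|\xi|\le\nu$ we have
$\cD(F_\xi e^{i\Psi_\xi})=f_\xi e^{i\Psi_\xi}$, where
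$f_\xi=O_1(\nu^8\delta(1+|\xi|)^{-m})$ for every $m$. By \eqref{w1} and
\eqref{dioph},
\[
\cL(be^{i\Psi_\xi})\approx e^{i\Psi_\xi}(i\omega_\xi+\cM_\xi)b,\qquad
\omega_\xi=\partial_t\Psi_\xi,\quad|\omega_\xi|\ge c\nu^5,
\]
where $\cM_\xi$ is a differential operator that maps $O_1(\delta')$ to
$O_1(\nu^4\delta')$. We set
\[
\phi_\xi=-\sum_{l=0}^M\Big(-\frac{\cM_\xi}{i\omega_\xi}\Big)^l
\frac{f_\xi}{i\omega_\xi}.
\]
Each term is smaller than the preceding one by a factor $\nu^{-1}$. Hence
$\phi\in\cP^*(\nu^3\delta)$, and $\cL\phi+\cD F\approx\cD E'$.
\end{pf}

From now on $L=\nu^7$.

\begin{prop}\label{prop:waves}
Let $R=O_1(a^2/K)$ be a real stress. There exist a closed set $\Sigma$, a
phase $\Phi$ satisfying \eqref{phase}, a real function $\phi\in\cP^*(a^3/K)$,
and real sums
\[
w=\sum_{0<|n|\le\nu}w_ne^{inK\Phi},\qquad
\widetilde R=\sum_{|n|\le2\nu}\widetilde R_ne^{inK\Phi},
\]
with $w_n=O_L(a)$ and $\widetilde R_n=O_L(aLK^{-2})$, such that
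\begin{gather}
\partial_t\Phi+(U+u^\sharp[\phi])\cdot\nabla\Phi=O_L(1/K),\label{transport}\\
\cL(\phi+w)+\cN(\phi+w,\phi+w)+\cD R\approx\cD\widetilde R .\label{afterwaves}
\end{gather}
The coefficients with $n\ne0$ are supported in $\Sigma$. All coefficients,
including those of $\phi$, are supported within distance $1$ of $\supp R$.
\end{prop}

\begin{pf}
Step 1. (The phase.) Apply Lemma~\ref{lem:linear} to $E=R$, regarded as a sum
with the single mode $\xi=0$. We obtain $\gamma^{(1)}=O_1(a^2/K)$ and
$\phi^{(1)}\in\cP^*(a^3/K)$. Write
$u^\sharp[\phi^{(1)}]=\sum u_\xi e^{i\Psi_\xi}$ and define
\[
\cU^1(z_0;\zeta)=\cU^0(z_0;\zeta)
+\sum_\xi u_\xi(z_0+\sN^{-1}\zeta)\,e^{i\xi\cdot\zeta}.
\]
Then $\cU^1-\cU^0=O_1(a^3/K)$. For $z_0\in\sN^{-1}\Gamma$, the field
$\cU^1(z_0;\zeta)$ is the value of $U+u^\sharp[\phi^{(1)}]$ at
$z_0+\sN^{-1}\zeta$. On the disjoint cells $z_0+\sN^{-1}\mathcal C$, where
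$z_0\in\sN^{-1}\Gamma$, we put
\[
\Phi(z)=\nu^{-3}\,\Phi^{\cU^1}(z_0;\sN(z-z_0)).
\]
Thus $\nabla\Phi=\nabla_y\Phi^{\cU^1}$, and
\begin{equation}\label{transport1}
\partial_t\Phi+(U+u^\sharp[\phi^{(1)}])\cdot\nabla\Phi=0 .
\end{equation}
Let $\Sigma$ be the union of the supports of the functions
$\beta_j^{\cU^1}(z_0;\sN(\,\cdot-z_0))$ for which $z_0\in\sN^{-1}\Gamma$ lies
within distance $3/4$ of $\supp R$. Then \eqref{phase} holds.

\step2 (The mean stress of the waves.) Let $\gamma_j\ge0$ be any functions
with $\gamma_j=O_1(a^2/K)$, supported within distance $3/4$ of $\supp R$.
Define $w$ by
\begin{equation}\label{wdef}
w_n=\beta\,c_n(|\nabla\Phi|),\qquad
\beta(z)=\sum_{j,z_0}\sqrt{K\gamma_j(z_0)}\;
\beta_j^{\cU^1}(z_0;\sN(z-z_0)).
\end{equation}
The square roots are constants. Therefore $w_n=O_L(a)$ and
$\{\beta,\Phi\}=0$.

By \eqref{w3}, the pairs of opposite harmonics contribute
$\cD\sum_{0<n\le\nu}\mathsf S_{nK\Phi}(w_n,w_n)$ to $\cN(w,w)$, up to a
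negligible term. The operator $\mathsf S$ is local and bilinear, and the rings
are disjoint. Hence
\[
\sum_{0<n\le\nu}\mathsf S_{nK\Phi}(w_n,w_n)=\cT^1\gamma,
\]
where $\cT^1$ is the operator \eqref{Tdef} with
\[
T^1_j=\sum_{0<n\le\nu}\ \sum_{l=0}^M\frac1n\Big(\frac{\nu^3}{nK}\Big)^l
S_l\big(\beta_j^{\cU^1}c_n,\beta_j^{\cU^1}c_n\big).
\]
In this formula $c_n=c_n(|\nabla_y\Phi^{\cU^1}|)$, and $S_l$ is computed in
the variable $y$ with the phase $\Phi^{\cU^1}$. In particular $\cT^1$ does not
depend on $\gamma$. The exponential decay of $c_n$ gives
$T_j^1=T_j^{\cU^1}+O_1(\nu^3/K)$. By \eqref{lip} and
Lemma~\ref{lem:lattice}~(1),
\begin{equation}\label{Tdiff}
\gamma=O_1(\delta)\quad\Longrightarrow\quad
(\cT^1-\cT^0)\gamma\in\cP(a^3\delta/K).
\end{equation}

\step3 (A second correction.) By Lemma~\ref{lem:lattice}~(2), we have
$\cN(\phi^{(1)},\phi^{(1)})\approx\cD S$ with $S\in\cP(a^7K^{-2})$. Apply
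Lemma~\ref{lem:linear} to
\[
E=S+(\cT^1-\cT^0)\gamma^{(1)}\in\cP(a^7K^{-2}).
\]
We obtain $\gamma^{(2)}=O_1(a^7K^{-2})$ and $\phi^{(2)}\in\cP^*(a^8K^{-2})$.
We now fix $\gamma=\gamma^{(1)}+\gamma^{(2)}\ge0$ in \eqref{wdef}, and put
$\phi=\phi^{(1)}+\phi^{(2)}$. Then \eqref{transport} follows from
\eqref{transport1}. Adding the two conclusions of Lemma~\ref{lem:linear}, with
their errors $E'_1$ and $E'_2$, we find
\[
\begin{split}
\cL\phi+\cN(\phi,\phi)+\cD(R+\cT^1\gamma)
\approx{}&\cD\big(E_1'+E_2'+(\cT^1-\cT^0)\gamma^{(2)}\big)\\
&+\cB(\phi^{(1)},\phi^{(2)})+\cN(\phi^{(2)},\phi^{(2)}).
\end{split}
\]
By \eqref{Tdiff} and Lemma~\ref{lem:lattice}~(2), the terms that contain
$\gamma^{(2)}$ or $\phi^{(2)}$ on the right come from stresses in
$\cP(a^{12}K^{-3})$. So the right-hand side is $\approx\cD\widetilde R_0$ with
$\widetilde R_0=O_L(K^{-2})$.

\step4 (The nonzero harmonics.) What remains of the left-hand side of
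\eqref{afterwaves} is
\begin{equation}\label{rest}
\big(\partial_t+(U+u[\phi])\cdot\nabla\big)w+u[w]\cdot\nabla(\Theta+\phi)
+\tilde d\Lambda w,
\end{equation}
together with the pairs $n+n'\ne0$ in $\cN(w,w)$. By \eqref{transport} and
\eqref{w1}, the expression \eqref{rest} is, up to a negligible term, a sum of
nonzero harmonics with coefficients $O_L(aL)$.

For the self-interaction we use the notation of Lemma~\ref{lem:profile}. We
have $\mathsf G_{nK\Phi}w_n=p_n/K+O_L(aLK^{-2})$. By \eqref{w1} and
\eqref{bracket}, the coefficient of $e^{ilK\Phi}$ is
\[
i\sum_{\substack{n+n'=l\\0<|n|,|n'|\le\nu}}
\big(np_n\{\Phi,w_{n'}\}+n'w_{n'}\{p_n,\Phi\}\big)+O_L(a^2\nu^2L^2/K).
\]
The sum vanishes if the restriction $|n|,|n'|\le\nu$ is dropped, by
\eqref{cancel}. The terms added in this way are exponentially small in $\nu$.
So this coefficient is $O_L(1)$.

Finally we apply \eqref{w2} to each nonzero harmonic. By \eqref{sizes} we
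obtain coefficients $\widetilde R_n=O_L(aLK^{-2})$ supported in $\Sigma$, and
\eqref{afterwaves} follows.
\end{pf}

For the second half of the stage, choose
$\sigma\in[a,a+1]\cap\lambda^{-1}\Z$ and put
\[
\omega=K^{3/4},\qquad\vartheta=\omega t-\sigma x_1,\qquad
j_0=\lceil a^6\rceil,\qquad h=\exp\big(-j_0\sin^2(\vartheta/2)\big).
\]
For every $r>0$, the mean of $h^r$ over a period is at most $C_ra^{-3}$.

\begin{prop}\label{prop:main}
Let $0<W\le1$ be a function of $z$ such that $\log W$ is $1$-Lipschitz, and
put $V=\min\{1,K^2W\}$. Let $R=O_1(a^2K^{-1}W)$ be a real stress, and let
$N\in\mathbb N$. If $K$ is large enough, there are a real smooth function $v$
and real smooth stresses $R'$ and $Z$, supported within distance $1$ of
$\supp R$, such that
\begin{gather}
|\cL v+\cN(v,v)+\cD R-\cD R'|\le K^{-N},\qquad
|R'|\le a^4\nu^9K^{-2}\,Vh,\label{m1}\\
|\partial^\alpha v|\le a\nu^2(\nu K)^{|\alpha|}V,\qquad
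|\partial^\alpha u[v]|\le a\nu^2(\nu K)^{|\alpha|}\qquad(|\alpha|\le N),
\label{m2}\\
|v-\cD Z|\le K^{-N},\qquad|Z|\le1 .\label{m3}
\end{gather}
The lower bound for $K$ depends only on $\varepsilon$, $N$, $\Omega$, $Q$ and
the constants in the hypotheses on $\Theta$, $U$ and $R$.
\end{prop}

\begin{pf}
Step 1. (Waves where the stress is large.) Take a cutoff $\chi=O_1(1)$ which
equals $1$ near $\{W\ge K^{-2}\}$ and is supported within distance $1$ of that
set. Apply Proposition~\ref{prop:waves} to $\chi R$. On the supports of all
the resulting coefficients we have $V\ge e^{-2}$, so the factor $V$ can be
inserted in their bounds. Also $(1-\chi)R=O_1(a^2K^{-3}V)$, and we add this
stress to $\widetilde R_0$. Then \eqref{afterwaves} holds for $R$ itself, with
\begin{equation}\label{Rtilde}
\widetilde R_n=O_L(aLK^{-2}V).
\end{equation}

\step2 (Two classes.) Let $\cA(\delta)$ consist of the sums
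\[
\psi=\sum_{|n|\le C\nu}\ \sum_{0<|j|\le Ca^6}\psi_{n,j}\,
e^{i(nK\Phi+j\vartheta)},\qquad
\psi_{n,j}=\begin{cases}O_L(\delta V),&n\ne0,\\
O_L(\delta V/K),&n=0.\end{cases}
\]
Let $\cS(\delta)$ consist of the stresses
\[
S=\sum_{|n|\le C\nu}S_n\,e^{inK\Phi},\qquad
S_n=\begin{cases}O_L(\delta V/K^2),&n\ne0,\\
O_L(\delta V/K),&n=0.\end{cases}
\]
In both classes, all coefficients are supported within distance $1$ of
$\supp R$, and those with $n\ne0$ are supported in $\Sigma$. The operators
below act on the families of coefficients. For instance, $\partial_\vartheta$
is multiplication of $\psi_{n,j}$ by $ij$, and its inverse preserves
$\cA(\delta)$. Note that $\widetilde R\in\cS(a^2)$.

Let $g$ be the multiple of $\cos^{2j_0}(\vartheta/2)$ that has mean $1$. It is
a trigonometric polynomial of degree $j_0$ whose coefficients are bounded by
$1$, and $0\le g\le Ca^3h$. We claim that there are a linear map $\cM$ and
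bilinear maps $\cB^\circ$, $\cQ$ with the following properties. If
$\psi\in\cA(\delta)$, $\psi'\in\cA(\delta')$, $S\in\cS(\delta)$ and
$\delta,\delta'\le a^2$, then
\begin{gather}
\cD((g-1)S)\in\cA(a^{25}\delta),\label{c1}\\
\cL\psi+\cB(\phi+w,\psi)\approx\omega\partial_\vartheta\psi+\cM\psi,\qquad
\cM\psi\in\cA(a^{25}\delta),\label{c2}\\
\tfrac12\cB(\psi,\psi')\approx\cB^\circ(\psi,\psi')+\cD\cQ(\psi,\psi'),
\label{c3}
\end{gather}
where $\cB^\circ(\psi,\psi')\in\cA(a^{25}\delta\delta')$ and
$\cQ(\psi,\psi')\in\cS(a^{25}\delta\delta')$.

\vskip2mm\noindent\underline{Proof of \eqref{c1}}.
The function $g-1$ has no mode $j=0$. The operator $\cD$ costs $C(\nu K)^2$ on
the modes with $n\ne0$, and $Ca^{14}$ on those with $n=0$.

\vskip2mm\noindent\underline{Proof of \eqref{c3}}.
Lemma~\ref{lem:wkb} applies to each phase $\Psi=nK\Phi+j\vartheta$ with
$(n,j)\neq(0,0)$. We take $\mu=|n|K$ if $n\ne0$, and $\mu=|j|\sigma\ge\nu L$
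if $n=0$. In both cases $\mathsf G_\Psi\psi_{n,j}=O_L(\delta V/K)$. For two
such phases the terms of order $K^2$ in the bracket cancel:
\[
\{\Psi,\Psi'\}=K(nj'-n'j)\{\Phi,\vartheta\}=O_L(a^8K).
\]
Consider the contribution of the modes $(n,j)$ and $(n',j')$ to $\cB$. There
are three cases.

(i) Suppose that $n+n'\ne0$. By \eqref{w1} and \eqref{bracket}, we obtain the
mode $(n+n',j+j')$ with a coefficient $O_L(a^8\delta\delta'V)$. If $j+j'=0$,
then \eqref{w2} converts it into a stress with a coefficient
$O_L(a^8\delta\delta'V/K^2)$.

(ii) Suppose that $n=n'=0$. If $j+j'\ne0$, the same computation gives a
coefficient $O_L(a^8\delta\delta'V/K^2)$. If $j+j'=0$, then \eqref{w3} gives a
stress $O_L(\delta\delta'V/K^2)$.

(iii) Suppose that $n=-n'\ne0$. We apply \eqref{w3} with the phase $nK\Phi$,
with the amplitudes $\psi_{n,j}e^{ij\vartheta}$ and
$\psi'_{-n,j'}e^{ij'\vartheta}$, and with $a^6\omega\le K/\nu$ in place of
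$L$. The operator $\mathsf S$ contains only spatial derivatives. Each of them
comes with a factor $1/K$, and costs at most $Ca^7$ on the exponentials. So
the contribution is $\approx\cD(e^{i(j+j')\vartheta}S)$ with
$S=O_L(\delta\delta'V/K)$. If $j+j'\ne0$, this is the mode $(0,j+j')$ with a
coefficient $O_L(a^{14}\delta\delta'V/K)$.

We collect the modes with $j+j'\ne0$ in $2\cB^\circ$, and the stresses with
$j+j'=0$ in $2\cQ$. At most $C\nu a^6$ pairs contribute to each coefficient.
This proves \eqref{c3}.

\vskip2mm\noindent\underline{Proof of \eqref{c2}}.
The computation above applies to $\cB(w,\psi)$, because $w$ has the modes
$(n,0)$ with coefficients $O_L(aV)$. Only modes with $j\ne0$ are produced. The
other terms are those of \eqref{rest} with $\psi$ in place of $w$, and they
preserve each mode. By \eqref{transport},
\[
\big(\partial_t+(U+u^\sharp[\phi])\cdot\nabla\big)(nK\Phi+j\vartheta)
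=j\omega+O_L(a^7).
\]
Differentiating a coefficient costs $L$. By \eqref{w1}, the terms
$u[\psi]\cdot\nabla(\Theta+\phi)$ and $\tilde d\Lambda\psi$ cost at most
$C\nu$. This proves \eqref{c2}.

\step3 (Concentration.) Define
\[
\mathcal F(\psi)=(\omega\partial_\vartheta)^{-1}
\Big[\cD\big((g-1)(\widetilde R+\cQ(\psi,\psi))\big)
-\cM\psi-\cB^\circ(\psi,\psi)\Big].
\]
By Step 2, $\mathcal F(0)\in\cA(a^{27}/\omega)\subset\cA(K^{-2/3})$. If
$\psi,\psi'\in\cA(1)$ and $\psi-\psi'\in\cA(\delta)$, then
\[
\mathcal F(\psi)-\mathcal F(\psi')\in\cA(a^{50}\delta/\omega)
\subset\cA(K^{-1/2}\delta).
\]
Let $\psi$ be the $M$-th iterate of $\mathcal F$ starting from $0$. The ranges
of $n$ and $j$ grow by a bounded factor at each iteration. We have
$\psi\in\cA(K^{-2/3})$ and $\mathcal F(\psi)-\psi\in\cA(K^{-M/2})$. In
particular $\omega\partial_\vartheta(\mathcal F(\psi)-\psi)$ is negligible.
Put
\[
v=\phi+w+\psi,\qquad R'=g\,\big(\widetilde R+\cQ(\psi,\psi)\big).
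\]
From \eqref{afterwaves}, \eqref{c2} and \eqref{c3} we get
\[
\cL v+\cN(v,v)+\cD R\approx\cD\big(\widetilde R+\cQ(\psi,\psi)\big)
+\omega\partial_\vartheta\psi+\cM\psi+\cB^\circ(\psi,\psi)\approx\cD R'.
\]

Since $\cQ(\psi,\psi)\in\cS(a^{25}K^{-4/3})\subset\cS(1/K)$, all its
coefficients are $O_L(K^{-2}V)$. Together with \eqref{Rtilde}, this gives
$|R'|\le Ca^4\nu^8K^{-2}Vh$. By \eqref{transport} we have
$\partial_t\Phi=O_L(1)$, so a derivative of any of the exponentials costs at
most $C\nu K$. Summing over the modes gives $v=O_{\nu K}(a\nu V)$. By
\eqref{w1}, $u[v]=O_{\nu K}(a\nu)$ up to a negligible term. Applying
\eqref{w2} to each mode gives $v\approx\cD Z$ with $|Z|\le CK^{-1/2}$. We
first choose $M$ and then take $K$ so large that the constants are absorbed.
This yields \eqref{m1}--\eqref{m3}.
\end{pf}

\noindent{\bf Proof of Theorem~\ref{thm:2}. }
We return to the original variables.

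\step1 (The induction hypothesis.) In case (a) we replace $t_2$ by $+\infty$.
Put $\eta_q=2^{-q}\eta$ and
\begin{gather*}
I_q=[-\eta_q,T+\eta_q],\qquad J_q=[t_1-\eta+\eta_q,\ t_2+\eta-\eta_q],\\
Q_q=\{x\in Q:\operatorname{dist}(x,\partial Q)\ge\eta_q\},
\end{gather*}
with $Q_q=\T^2$ in case (c). By decreasing $\eta$, we may assume that
$\eta<\min\{1,t_1\}$, that $\bar\theta$ is supported in $\R\times Q_0$, and
that the hypotheses on $\cE(\bar\theta)$ hold on $[-2\eta,T+2\eta]$.

We shall choose integers $\ell_q$ with $\ell_0=10^4$ and
$\ell_{q+1}\in\{\ell_q,\ell_q+1\}$. Starting from $A_0=\lambda_0=K_0$, define
\begin{gather*}
\nu_q=K_q^{1/\ell_q},\qquad a_q=K_q^\kappa,\qquad N_q=4\ell_q^3,\qquad
\rho_q=\frac{A_q^2a_q^2}{\lambda_qK_q},\\
K_{q+1}=K_q\nu_q,\qquad\lambda_{q+1}=\lambda_qK_q\nu_q^3,\qquad
A_{q+1}=A_qa_q\nu_q^8 .
\end{gather*}
By induction,
\begin{equation}\label{param}
K_q\le A_q\le\lambda_q,\qquad 2^qK_q\le\lambda_q\le K_q^{2\ell_q},\qquad
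\nu_{q+1}\le\nu_q^2,\qquad\rho_q\ge\lambda_q^{-2}.
\end{equation}
Let $\partial_q$ denote differentiation in the variables
$z_q=(A_q\lambda_qt,\lambda_qx)$. We construct $\theta_q$, $R_q$ and $W_q$
with the following properties.
\begin{itemize}
\item[(H1)] The function $\theta_q-\bar\theta$ and the stress $R_q$ are smooth
and have compact support in $J_q\times Q_q$. For $t\in I_q$ we have
$\cE(\theta_q)=\cD R_q$.
\item[(H2)] $|\partial_q^\alpha\theta_q|+|\partial_q^\alpha u[\theta_q]|
\le A_q\nu_q^{-|\alpha|}$ for $|\alpha|\le N_q$.
\item[(H3)] $|R_q|\le\rho_qW_q$, where $0<W_q\le1$ and $\log W_q$ is
$1$-Lipschitz in $z_q$.
\item[(H4)] $|\int(\theta_q-\bar\theta)\varphi\,dx|
\le(\eta-\eta_q)\|\varphi\|_{C^2}$ for all $t$ and $\varphi$.
\end{itemize}
For $q=0$ we take $\theta_0=\bar\theta$ and $W_0=1$, and we let $R_0$ be
$\mathcal R\cE(\bar\theta)$ multiplied by a cutoff in time. Since
$\rho_0=a_0^2$, the four properties hold when $K_0$ is large.

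In Steps 2--4 we pass from $q$ to $q+1$, for either value of $\ell_{q+1}$,
under a condition $K_q\ge K^*(\ell_q)$. The threshold $K^*(\ell_q)$ and the
constants depend on $\ell_q$ and on the data of the theorem, but not otherwise
on $q$. We drop the index $q$ from $K$, $a$, $\nu$ and $\ell$, and we put
$\delta_q=\lambda_{q+1}^{-\ell-10}$. Since $\lambda_{q+1}\le\nu^{3\ell^2}$, we
have
\begin{equation}\label{tiny}
\nu^{-N_q}\le\lambda_{q+1}^{-10}\,\delta_q .
\end{equation}

\step2 (Mollification and perturbation.) Let $P_q$ be convolution in $z_q$
with a smooth kernel that depends only on $\ell$, is supported in the unit
ball, has integral $1$, and has vanishing moments of orders $1,\dots,N_q$. Put
\[
\theta^*=\bar\theta+P_q(\theta_q-\bar\theta).
\]
By (H2) and Taylor's formula,
$|\partial_q^\alpha(\theta^*-\theta_q)|\le CA_q\nu^{-N_q}$ for
$|\alpha|\le2$. We use this with $\|u[f]\|_{C^m}\le C\|f\|_{C^{m+1}}$ and, on
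the torus, $\Lambda f=-\nabla^\perp\cdot u[f]$. It follows that
$|\cE(\theta^*)-\cE(\theta_q)|\le C\lambda_q^4\nu^{-N_q}$. By (H2) again, the
$z_q$-derivatives of $\cE(\theta_q)$ of order $N_q-1$ are bounded by
$CA_q^2\lambda_q\nu^{-N_q}$. The same bound therefore holds for
$\cE(\theta_q)-P_q\cE(\theta_q)$. Consequently
\begin{equation}\label{moll}
|\cE(\theta^*)-\cD P_qR_q|\le C\lambda_q^4\nu^{-N_q}\qquad\text{for }
t\in I':=[-\tfrac34\eta_q,\,T+\tfrac34\eta_q].
\end{equation}

In the variables $z_q$, put
\[
\Theta=\frac{\theta^*}{A_q},\qquad U=\frac{u[\theta^*]}{A_q},\qquad
R=\frac{\lambda_q}{A_q^2}P_qR_q,\qquad\tilde d=\frac d{A_q}\le\frac1K .
\]
Then $\Theta=O_1(1)$, and $R=O_1(a^2K^{-1}W_q)$ by (H3). Also $U=O_1(1)$.
Indeed, the translation invariant part of $u[\,\cdot\,]$ commutes with $P_q$,
and the part that comes from $G^{\rm reg}$ in case (a) maps $L^\infty$ to
every $C^m$.

We apply Proposition~\ref{prop:main} with $\varepsilon=1/\ell$,
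$\lambda=\lambda_q$, $W=W_q$ and $N=4(\ell+1)^3$. Let $V_q$ and $h_q$ be the
functions $V$ and $h$ of that proposition, evaluated at $z_q$. Put
\[
v_q=A_q\,v(z_q),\qquad R_q'=A_q^2\lambda_q^{-1}R'(z_q),\qquad
\widetilde\theta=\theta^*+v_q .
\]
By \eqref{m1}, \eqref{tiny} and \eqref{moll},
\[
f:=\cE(\widetilde\theta)-\cD R_q'\quad\text{satisfies}\quad|f|\le\delta_q
\text{ for }t\in I'.
\]
The supports have grown by at most $2/\lambda_q\le\eta_q/4$. Hence
$\widetilde\theta-\bar\theta$, $R_q'$ and $f|_{I'}$ are supported in
$J_{q+1}\times Q_{q+1}$. By \eqref{m3},
\begin{equation}\label{weak}
\Big|\int(\widetilde\theta-\theta_q)\varphi\,dx\Big|
\le C\big(A_q\lambda_q^{-2}+\delta_q\big)\|\varphi\|_{C^2}
\le C\lambda_q^{-1}\|\varphi\|_{C^2}.
\end{equation}

\step3 (The moments.) Let $(\mathsf p_j)$ be a basis of $\mathscr K$, and fix
$e_j\in C_c^\infty(Q_0)$ with $\int e_i\mathsf p_j=\delta_{ij}$. We look for
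$\theta_{q+1}=\widetilde\theta+\pi$, where $\pi=\sum_jb_j(t)e_j$, such that
$\cE(\theta_{q+1})\perp\mathscr K$. The range of $\cD$ is orthogonal to
$\mathscr K$, so this is the system
\begin{equation}\label{ode}
\dot b_j=-\int\big(f+\cB(\widetilde\theta,\pi)+\cN(\pi,\pi)\big)\,
\mathsf p_j\,dx .
\end{equation}
We solve it with $b=0$ at the left endpoint of $I'$. By \eqref{moment}, the
coefficients of its linear part are integrals of $\widetilde\theta$ against
fixed smooth functions. They are bounded independently of $q$, by (H4) and
\eqref{weak}. Gronwall's inequality shows that the solution exists on $I'$ and
satisfies $|b|+|\dot b|\le C\delta_q$.

The solution $b$ vanishes before $J_{q+1}$, because $f$ does. In cases (b) and
(c), Lemma~\ref{lem:kernel} shows that
$\int(\theta_{q+1}-\bar\theta)\mathsf p_j$ is constant in time, hence zero. So
$b_j=\int(\bar\theta-\widetilde\theta)\mathsf p_j$ also vanishes after
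$J_{q+1}$.

Put $A'=A_qa\nu^2$ and $\omega'=A_q\lambda_q\nu K\ge A'$. By \eqref{m2},
$|\partial_t^m\widetilde\theta|\le CA'(\omega')^m$ for $m\le N_{q+1}$. The
system \eqref{ode} can be written as
\[
\dot b_j=-\int\big(\partial_t\widetilde\theta
+\cN(\theta_{q+1},\theta_{q+1})\big)\,\mathsf p_j\,dx .
\]
Differentiating this and using \eqref{moment}, we get
$|\partial_t^mb|\le CA'(\omega')^m$ for $m\le N_{q+1}$, by induction on $m$.
We now multiply $b$ by a cutoff that is supported in the interior of $I'$ and
equals $1$ near $I_{q+1}$. Each derivative of the cutoff costs
$C/\eta_q\le\lambda_q$. This defines $\theta_{q+1}$ for all $t$, and
\[
|\partial_q^\alpha\theta_{q+1}|+|\partial_q^\alpha u[\theta_{q+1}]|
\le CA_qa\nu^2(\nu K)^{|\alpha|}\qquad(|\alpha|\le N_{q+1}).
\]
Passing from $\partial_q$ to $\partial_{q+1}$ gains at least a factor
$(K\nu^3)^{-1}$ for each derivative. Since $\nu_{q+1}\le\nu^2$, we obtain (H2)
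for $q+1$. Property (H4) follows from \eqref{weak}, the bound for $b$, and
$\lambda_q\ge2^qK$.

\step4 (The new stress.) For $t$ near $I_{q+1}$, the function
$f'=\cE(\theta_{q+1})-\cD R_q'$ is orthogonal to $\mathscr K$, is supported in
$J_{q+1}\times Q_{q+1}$, and satisfies $|f'|\le C\lambda_{q+1}^2\delta_q$. Let
$0\le\chi(t)\le1$ be a cutoff that is supported in this neighborhood and
equals $1$ on $I_{q+1}$. We put
\[
R_{q+1}=R_q'+\chi\,\mathcal Rf',\qquad
W_{q+1}=\max\{V_qh_q,\ \lambda_{q+1}^{-\ell}\}.
\]
Then (H1) holds. Since $\rho_{q+1}\ge A_q^2\lambda_q^{-1}a^4\nu^{12}K^{-2}$,
the estimate \eqref{m1} gives $|R_q'|\le\frac12\rho_{q+1}V_qh_q$.
Lemma~\ref{lem:inverse} and \eqref{param} give
$|\chi\mathcal Rf'|\le\frac12\rho_{q+1}\lambda_{q+1}^{-\ell}$. The Lipschitz
constant of $\log W_{q+1}$ in the variables $z_q$ is at most
$1+j_0(\omega+\sigma)\le K$. So (H3) holds, and the induction step is
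complete.

We may assume that $K^*(\ell)\ge2^\ell$. Take $K_0\ge K^*(\ell_0)$ large
enough for Step 1. Set $\ell_{q+1}=\ell_q+1$ if $K_{q+1}\ge K^*(\ell_q+1)$,
and $\ell_{q+1}=\ell_q$ otherwise. Then $K_q\ge K^*(\ell_q)$ for all $q$.
Since $\nu_q\ge2$, we have $K_q\to\infty$, and hence $\ell_q\to\infty$.

\step5 (Convergence.) Because $\ell_q\to\infty$, we have
$\log K_{q+1}/\log K_q\to1$. It follows from the definitions that
\begin{equation}\label{asymp}
K_q=\lambda_q^{o(1)},\qquad\lambda_{q+1}=\lambda_q^{1+o(1)},\qquad
A_q=\lambda_q^{\kappa+o(1)},\qquad\rho_q=\lambda_q^{2\kappa-1+o(1)}\to0 .
\end{equation}
Fix $0<r<\kappa$ and let $X_q=\sup_t\int_QW_q^r\,dx$. Divide $Q$ into squares
whose side lies between $1/\lambda_q$ and $2/\lambda_q$. At a fixed time, on
each of these squares, $V_q$ varies by a bounded factor and the mean of
$h_q^r$ is at most $C_ra_q^{-3}$. Since $V_q\le K_q^2W_q$, we obtain
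\[
X_{q+1}\le C_rK_q^{2r-3\kappa}X_q+|Q|\,\lambda_{q+1}^{-r\ell_q},
\]
where $C_r$ depends only on $r$. For large $q$ we have $r\ell_q\ge1$ and
$C_rK_q^{2r-3\kappa}\le\frac12(\lambda_{q+1}/\lambda_q)^{3r-3\kappa}$. Hence
$X_q\le C\lambda_q^{3r-3\kappa}$ with $C$ independent of $q$.

Let $1<p<3$. We use \eqref{m2}, the inequality $V_q^p\le K_q^{2r}W_q^r$, and
\eqref{asymp}. Uniformly in $t$, they give
\[
\|v_q\|_{L^p}+\lambda_{q+1}^{-1}\|\nabla v_q\|_{L^p}
\le CA_{q+1}(K_q^{2r}X_q)^{1/p}\le\lambda_q^{-\kappa(3/p-1)+3r+o(1)}.
\]
By interpolation,
$\|v_q\|_{W^{s,p}}\le\lambda_q^{s-\kappa(3/p-1)+3r+o(1)}$. If
$s<\kappa(3/p-1)$, this is summable once $r$ is small. The construction does
not depend on $r$, $s$ or $p$. The remaining part $\theta_{q+1}-\theta_q-v_q$
of the increment is at most $\lambda_q^{-1}$ in $C_tC^1_x$, by Steps 2 and 3.
So $\theta_q$ converges to a limit $\theta$ in all the spaces \eqref{reg}.

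In particular $\theta_q\to\theta$ in $C([0,T];L^2)$, and
$u[\theta_q]\theta_q\to u[\theta]\theta$ in $C([0,T];L^1)$. Also $R_q\to0$
uniformly. By (H1), $\theta$ is a weak solution of \eqref{SQG}. The other
assertions follow from (H1) and (H4).
\hfill$\Box$

\vskip3mm

\noindent{\bf Proof of Theorem~\ref{thm:1}. }
Take nonzero functions $\chi\in C_c^\infty(T/3,2T/3)$ and
$\varphi\in C_c^\infty(Q)$ with $\varphi\perp\mathscr K$. In cases (b) and (c)
let $\bar\theta=\chi(t)\varphi(x)$. By Lemma~\ref{lem:kernel} it satisfies the
hypotheses of Theorem~\ref{thm:2}, with $t_1=T/3$ and $t_2=2T/3$.

In case (a), take $e_j\in C_c^\infty(Q)$ dual to $(\mathsf p_j)$ as above, and
put
\[
\bar\theta=\delta\chi(t)\varphi+\sum_jb_j(t)e_j,\qquad
\dot b_j=-\int\cN(\bar\theta,\bar\theta)\,\mathsf p_j\,dx,\qquad b(0)=0 .
\]
For small $\delta>0$ the solution $b$ exists up to time $T+2$, and it vanishes
for $t\le T/3$. We cut it off after time $T+1$. Then $\bar\theta$ satisfies
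the hypotheses with $t_1=T/3$ and $t_2=T+2$. It is not zero at the times when
$\chi\neq0$, because $\varphi$ is not in the span of the $e_j$.

In each case we apply Theorem~\ref{thm:2} with $\eta$ small. The resulting
solution is not identically zero, and it vanishes near the required endpoints.
Its integral is constant in time, and so is zero. Therefore
$\mathcal H(\theta(t))>0$ whenever $\theta(t)\ne0$, while
$\mathcal H(\theta(0))=0$.
\hfill$\Box$

\end{document}
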